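\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Tm}{T_{\max}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Blow-up or convergence for Keller--Segel]{A {\L}ojasiewicz inequality at infinity and finite-time blow-up of Keller--Segel system without symmetry}
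\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every solution of the fully parabolic Keller--Segel system on a smooth bounded planar domain either blows up in finite time or converges to a single stationary solution, provided that its mass is not a multiple of $4\pi$. No symmetry and no a priori bound is assumed. The same holds on the flat torus, and on every closed oriented surface, with $8\pi$ in place of $4\pi$. In particular, the unbounded solutions found by Horstmann and Wang in 2001 blow up in finite time. We also show that at every supercritical mass an open set of initial data leads to finite-time blow-up. The proofs combine a {\L}ojasiewicz-type inequality for states of very negative free energy with a pointwise lower bound on the density along the flow.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time behavior of the two-dimensional Keller--Segel chemotaxis system
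\begin{equation}\label{KS}
\begin{cases}
\p_t\rho=\Delta\rho-\na\cdot\big(\rho\,\na(c-V)\big),\\
\tau\,\p_t c=\Delta c-\alpha c+\rho-\bar\rho ,
\end{cases}
\end{equation}
posed on the flat torus, or on a bounded domain with Neumann boundary conditions. Here $\rho$ is a density of cells with conserved mass $M$, a bar denotes the spatial average, $c$ is the concentration of the attractant minus its average, and $V$ is an external potential. The classical fully parabolic model \cite{KS} is the case $\tau=\alpha=1$, $V=0$; subtracting the average of the concentration has no effect on $\rho$. For $\tau=0$ the system is a McKean--Vlasov equation with attractive Coulomb interaction.

The free energy of \eqref{KS} is
\begin{equation}\label{energy}
\cF(\rho,c):=\int\Big(\rho\log\rho+\rho V-\rho c+\frac12|\na c|^2+\frac\alpha2c^2\Big),
\end{equation}
and the system is its gradient flow for the product of the Wasserstein metric in $\rho$ and an $L^2$ metric in $c$ \cite{BCKKLL}. We measure the squared size of the gradient by
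\begin{equation}\label{defD}
\cD(\rho,c):=\int\rho\,|\na(\log\rho+V-c)|^2+\int(\Delta c-\alpha c+\rho-\bar\rho)^2 .
\end{equation}
Along a solution,
\begin{equation}\label{dissipation}
\frac{d}{dt}\cF=-\int\rho\,|\na(\log\rho+V-c)|^2-\tau\int(\p_tc)^2\le-\frac{\cD}{1+\tau}.
\end{equation}

Solutions that remain uniformly bounded converge to equilibrium. This was proved by Feireisl, Lauren\c cot and Petzeltov\'a \cite{FLP} for the fully parabolic system on planar domains, and by Choi, Jeong and Seo \cite{CJS} for McKean--Vlasov equations on the torus, including \eqref{KS} with $\tau=0$. On the other side, Horstmann and Wang \cite{HW} found solutions of supercritical mass that are not bounded. Their argument does not say whether a singularity ever forms or whether the density merely grows as $t\to\infty$. For $\tau>0$ and data without symmetry this is a long-standing question; see the surveys \cite{BBTW,LW}.

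\medskip
\noindent\textbf{Main result.}
Let $M_c=4\pi$ on a bounded domain and $M_c=8\pi$ on the torus. We show that \emph{if $M$ is not a multiple of $M_c$, then every solution either blows up in finite time or converges smoothly to a single stationary solution}; see Theorem~\ref{thm-main}. At these masses, the boundedness hypothesis of the two-dimensional convergence theorems is therefore automatic for global solutions. Moreover, every solution that starts below the energy of all stationary solutions blows up in finite time. A second criterion, Theorem~\ref{thm-criterion}, holds at all masses. It implies that finite-time blow-up is possible exactly when $M>M_c$; see Theorem~\ref{thm-critical}.

\medskip
\noindent\textbf{{\L}ojasiewicz inequality at infinity.}
Consider a gradient flow $\dot x=-\na F(x)$. Near a critical point $x_*$, the inequality $|\na F|\ge\gamma|F-F(x_*)|^\theta$ with $\theta<1$ forces convergence. This is the method of {\L}ojasiewicz and Simon \cite{Si}, which \cite{CJS} carried over to the Wasserstein space. An inequality of the same form,
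\begin{equation}\label{Linfty}
|\na F|\ge\gamma|F|^\theta\quad\text{for }F\ll-1,\qquad\theta>\tfrac12,
\end{equation}
plays the complementary role: it prevents a trajectory of low energy from existing for all time. For \eqref{energy} we prove an inequality of this kind with an exponential in place of the power, but with the factor $\min\rho$ in front (Theorem~\ref{thm-LS}). Most of the remaining work goes into controlling this factor along the flow.

\medskip
\noindent\textbf{Prior results and background.}
We recall the results closest to ours.

\smallskip
\noindent\emph{Critical mass and unbounded solutions.}
Childress and Percus \cite{CP} predicted a mass threshold for chemotactic collapse in two dimensions. On a smooth bounded domain, solutions with $M<4\pi$ are global and bounded \cite{NSY,GZ}. For $M>4\pi$ with $M\notin4\pi\N$, the energies of stationary solutions are bounded below while $\cF$ is not. This gives solutions that blow up in finite or infinite time \cite{HW}; see also \cite{SS}. Concentration of mass at blow-up points is studied in \cite{NSS}.

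\smallskip
\noindent\emph{Radial blow-up in the fully parabolic system.}
Herrero and Vel\'azquez \cite{HV} constructed radial solutions that blow up in finite time, and Schweyer \cite{Sch} obtained a radially stable blow-up regime. Winkler \cite{W} proved finite-time blow-up for radial data of low energy in dimensions $n\ge3$ by means of an inequality of the form \eqref{Linfty}. The idea of using such an inequality for the Keller--Segel system is his. Two-dimensional radial results are due to Mizoguchi and Winkler \cite{MW} and to Mizoguchi \cite{Mi}. In these works symmetry confines all concentration to one known point. To our knowledge, no energy criterion for finite-time blow-up was available for $\tau>0$ without symmetry.

\smallskip
\noindent\emph{The parabolic--elliptic system.}
When $\tau=0$, localized second moments give finite-time blow-up without symmetry \cite{Na,SS}. The quantization of mass for blow-up in infinite time has been studied in depth by Senba and Suzuki; see \cite{Su1,Su2}. For $\tau=0$ our Theorem~\ref{thm-main} is close to that theory, and its main novelty lies in the case $\tau>0$. There $c$ is no longer determined by $\rho$, and the moment identities do not close.

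\smallskip
\noindent\emph{Gradient inequalities.}
Besides \cite{FLP,CJS}, we mention the metric theory of Hauer and Maz\'on \cite{HM}, and the work of Monmarch\'e \cite{Mo} relating {\L}ojasiewicz inequalities to log-Sobolev inequalities for particle systems. These works concern the approach to equilibrium.

\medskip
\noindent\textbf{Remark on the existence of solutions.}
We take two facts from the standard theory. Under \textbf{(A1)}--\textbf{(A3)} below, \eqref{KS} has a unique maximal solution, continuous on $[0,\Tm)$ with values in $C^0\times W^{1,4}$, which is smooth for $t>0$ and has $\rho>0$. Furthermore,
\begin{equation}\label{continuation}
\begin{gathered}
\text{if }\sup_{t<\Tm}\|\rho(t)\|_{L^2}<\infty,\text{ then }\Tm=\infty\\
\text{and }\sup_{t\ge1}\|(\rho,c)(t)\|_{C^k}<\infty\text{ for all }k.
\end{gathered}
\end{equation}
Indeed, an $L^2$ bound on $\rho$ bounds $\na c$ in every $L^p$ with $p<\infty$. Heat semigroup estimates then bound $\rho$ in $L^\infty$, and parabolic regularity gives the rest. See \cite[Lemmas 3.1 and 3.2]{BBTW} and \cite[Lemma 5.2]{CJS}; a smooth potential or a smooth metric does not affect these arguments. In particular $\Tm<\infty$ implies that $\rho$ is unbounded, and we then say that the solution blows up in finite time.

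\subsection{Main theorems}
Our standing assumptions are the following.
\begin{enumerate}[label=\textbf{(A\arabic*)}]
\item $\Omega$ is a compact, connected, oriented, smooth Riemannian surface whose boundary is smooth or empty. On $\p\Omega$ we impose $\p_{\mathbf n}\rho=\p_{\mathbf n}c=0$.
\item $\tau\ge0$, $\alpha\ge0$, and $V\in C^\infty(\Omega)$ satisfies $\p_{\mathbf n}V=0$ on $\p\Omega$.
\item $\rho_0\in C^0(\Omega)$ is positive with mass $M$, and $c_0\in W^{1,\infty}(\Omega)$ has mean zero. If $\tau=0$, then $c_0$ solves the second equation of \eqref{KS}.
\end{enumerate}
Nonnegative data of positive mass become positive at once, so they are covered after a shift of time. We write $\N=\{1,2,\dots\}$ and
\[
M_c:=4\pi\ \text{ if }\p\Omega\ne\emptyset,\qquad M_c:=8\pi\ \text{ if }\p\Omega=\emptyset .
\]
A \emph{state} is a pair $(\rho,c)$ of $C^2$ functions satisfying the boundary conditions, with $\rho>0$, $\int\rho=M$ and $\int c=0$. It is \emph{stationary} if $\cD(\rho,c)=0$.

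\begin{theorem}[{\L}ojasiewicz inequality at infinity]\label{thm-LS}
For every $M>0$ there is $\gamma=\gamma(\Omega,M,\alpha,V)>0$ such that every state with $\cF(\rho,c)\le0$ satisfies
\begin{equation}\label{eq-LS}
1+\cD(\rho,c)\ \ge\ \gamma\,\big(\min_\Omega\rho\big)\,e^{\gamma|\cF(\rho,c)|}.
\end{equation}
\end{theorem}

The next theorem is the main result of the paper.

\begin{theorem}[blow-up or convergence]\label{thm-main}
Assume \textup{\textbf{(A1)}--\textbf{(A3)}} and $M\notin M_c\N$. Then either $\Tm<\infty$, or $(\rho(t),c(t))$ converges in $C^\infty(\Omega)$ to a stationary state as $t\to\infty$.
\end{theorem}

\begin{corollary}[energy threshold]\label{cor-threshold}
Let $M\notin M_c\N$, and let $\cF_*(M)$ be the infimum of $\cF$ over the stationary states of mass $M$, with $\inf\emptyset=+\infty$. Then $\cF_*(M)>-\infty$, and every solution with $\cF(\rho_0,c_0)<\cF_*(M)$ blows up in finite time.
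\end{corollary}

The threshold cannot be raised, because stationary states are global solutions. If we allow it to depend on weak norms of the data, no mass has to be excluded.

\begin{theorem}[blow-up criterion at every mass]\label{thm-criterion}
Assume \textup{\textbf{(A1)}--\textbf{(A3)}}. For all $M,L>0$ there is $K=K(\Omega,M,\tau,\alpha,V,L)>0$ with the following property. If
\[
\|c_0\|_{L^2}+\int\log_+\frac1{\rho_0}\le L\qquad\text{and}\qquad\cF(\rho_0,c_0)\le-K,
\]
then $\Tm\le7\,|\cF(\rho_0,c_0)|^{-1/4}$.
\end{theorem}

\subsection{Main idea}
The following heuristic picture is not used in the proofs, but it shows what is new in the absence of symmetry. Place two aggregates of mass $8\pi$ and width $\eps$ at distance $r\gg\eps$. Their free energy is about $32\pi\log r$, whatever the value of $\eps$. When $\tau>0$, a moving aggregate has to drag its peak of attractant along, which creates a friction of order $\log(1/\eps)$. The dissipation is then only about $1/(r^2\log(1/\eps))$. Very thin aggregates can thus have very negative energy and almost no dissipation, and one should not expect \eqref{Linfty} to hold as it stands.

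A local virial identity shows that this is the only obstruction. With $H$ denoting the entropy, which is of order $\log(1/\eps)$ in the example, we prove
\[
-\cF\le C+C\log\big((1+\cD)H\big).
\]
Next, a very thin aggregate is far from equilibrium with any positive background density, since the background falls into it. Quantitatively, $H\le C(1+\cD)/\min\rho$. Together these two estimates give Theorem~\ref{thm-LS}.

Because \eqref{eq-LS} is exponential, it suffices to show that $\log(1/\min\rho)$ is much smaller than $|\cF|$ at suitable times. Here attraction helps. In the equation for $-\log\rho$, and also in its adjoint equation, the singular part $-\rho$ of $\Delta c$ has a favorable sign. What remains of $\Delta c$ is controlled by the dissipation. This gives the required bound on bounded time intervals, and hence Theorem~\ref{thm-criterion}. To make the bound uniform in time, we must know that the aggregates never contain all of the mass. They carry multiples of $M_c$, and this is where the condition $M\notin M_c\N$ enters.

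\subsection{Examples and application}

\begin{example}[the classical model]
Take $\tau=\alpha=1$ and $V=0$ on a smooth bounded planar domain. By Theorem~\ref{thm-main}, every unbounded solution with $M\notin4\pi\N$ blows up in finite time. The same holds for other values of $\tau$ and $\alpha$, and so for the solutions of \cite{HW}. By Theorem~\ref{thm-critical}, at every mass $M>4\pi$ there is a nonempty open set of data that blow up in finite time.
\end{example}

\begin{example}[McKean--Vlasov equation on the torus]
Take $\tau=0$ and $\Omega=\R^2/\mathbb Z^2$. After dividing $\rho$ and $c$ by $M$, we obtain the two Keller--Segel models of \cite{CJS} with sensitivity $\chi=M$. For $\chi>0$ outside $8\pi\N$, the uniform bound assumed in \cite[Theorem 6.2]{CJS} can therefore be replaced by global existence when $n=2$.
\end{example}

\begin{remark}[on the mass assumption]
Theorem~\ref{thm-main} is false without a condition on $M$. Theorem~\ref{thm-sphere} gives an example with $M=M_c$ and $V\neq0$ in which every solution is global and unbounded. We do not decide whether blow-up in infinite time can occur at $M\in M_c\N$ in the classical case $V=0$. Our arguments are specific to two dimensions.
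\end{remark}

\textit{Organization of the paper:}
Section~\ref{sec-quant} fixes the setting and proves the quantization of mass. Section~\ref{sec-lower} bounds the density from below along the flow. Theorem~\ref{thm-LS} is proved in Section~\ref{sec-LS}, and the other main results in Section~\ref{sec-proofs}. Section~\ref{sec-app} identifies the critical mass and gives the example of blow-up in infinite time.

\section{Quantization of mass}\label{sec-quant}

\subsection{Setting}
We first remove the boundary. If $\p\Omega=\emptyset$, let $\Sigma=\Omega$. Otherwise let $\Sigma$ be the double of $\Omega$, with the conformal structure obtained by reflecting isothermal boundary charts. In both cases $\Sigma$ is a closed Riemann surface, and in a holomorphic chart its metric is $e^\sigma|dx|^2$ with $\sigma$ Lipschitz. A $C^2$ function with vanishing normal derivative extends evenly to a $C^2$ function on $\Sigma$. Thus states and solutions extend to states and solutions, and doubling multiplies $M$, $\cF$ and $\cD$ by two. \emph{From now on we work on $\Sigma$, where the critical mass is $8\pi$.} Constants $C$ depend only on $\Omega,M,\alpha,V$, and also on $\tau$ when they concern solutions. We write $\|\cdot\|_p$ for the $L^p$ norm.

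The metric of $\Sigma$ is conformal and bi-Lipschitz to a smooth one. Hence the Poincar\'e, Sobolev, Gagliardo--Nirenberg and Trudinger inequalities hold, and the mean-zero Green function of $-\Delta$ satisfies
\begin{equation}\label{green}
\Big|G(x,y)+\frac1{2\pi}\log d(x,y)\Big|\le C .
\end{equation}
We also write $G$ for the corresponding operator. Trudinger's inequality and the bound $ab\le a\log(e+a)+e^b$ for $a\ge0$ give
\begin{equation}\label{trudinger}
\int\eta\varphi^2\le C\Big(1+\int\eta\log(e+\eta)\Big)\|\varphi\|_{H^1}^2\qquad\text{for }\eta\ge0,\ \varphi\in H^1 .
\end{equation}

To a state we associate the functions
\begin{gather*}
\Phi=c-V,\qquad\mu=\log\rho-\Phi,\qquad q=\Delta c-\alpha c+\rho-\bar\rho,\\
f=\bar\rho+\alpha c+q-\Delta V,\qquad\psi=\Phi-G\rho,
\end{gather*}
and the numbers
\[
h=1+\cD=1+\int\rho|\na\mu|^2+\|q\|_2^2,\qquad H=1+\int\rho\log(e+\rho).
\]
Since $(\alpha-\Delta)c=\rho-\bar\rho-q$, we have $\|c\|_2\le\|G(\rho-q)\|_2\le C\sqrt h$. Therefore
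\begin{equation}\label{basic}
\Delta\Phi=f-\rho,\qquad\Delta\psi=f-\bar\rho,\qquad\|c\|_2+\|f\|_2+\|\psi\|_{H^2}\le C\sqrt h .
\end{equation}

Fix finitely many holomorphic charts, each identified with a neighborhood of the closed disc $\overline{B_4}\subset\R^2$, such that the discs $B_1$ cover $\Sigma$. In one of them, let $u=e^\sigma\rho$ on $B_4$ and $u=0$ elsewhere, so that $u\,dx$ is the distribution of mass in $B_4$. Put $\Gamma(x)=-\frac1{2\pi}\log|x|$ and $w=\Phi-\Gamma*u$. With Euclidean derivatives,
\begin{equation}\label{localeq}
\na u=u\,\na\Gamma*u+ub\quad\text{in }B_4,\qquad b=\na(\mu+\sigma)+\na w .
\end{equation}
We have $\Delta w=e^\sigma f$ in $B_4$ and $\|w\|_{L^2(B_4)}\le C\sqrt h$, so the $H^2$ norm of $w$ on any smaller disc is at most $C\sqrt h$. By the Sobolev inequality and \eqref{trudinger},
\begin{equation}\label{bbounds}
\int_{B_3}u|\na(\mu+\sigma)|^2+\|\na w\|_{L^4(B_3)}^2\le Ch,\qquad\int_{B_3}u|b|^2\le ChH .
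\end{equation}

The next two lemmas are static forms of the symmetrization and $\eps$-regularity arguments of Nagai, Senba and Suzuki \cite{NSS,Su1}. Fix a smooth $\phi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and set $X_{a,r}(x)=(x-a)\,\phi(|x-a|/r)$.

\begin{lemma}[local virial identity]\label{lem-virial}
Let $u\ge0$ on $\R^2$ with $\int u\le M$. For a compactly supported Lipschitz vector field $X$, define
\[
P_u(X)=\frac1{4\pi}\iint\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^2}\,u(x)u(y)\,dx\,dy-\int u\,\na\cdot X .
\]
\begin{enumerate}[label=(\arabic*),leftmargin=2em]
\item If $u$ is Lipschitz near $\supp X$ and $\na u=u\na\Gamma*u+ub$ there, then $P_u(X)=\int u\,b\cdot X$.
\item Let $m(a,r)=\int_{B(a,r)}u$ and $\cT(a,r)=\int_{|y-a|\ge r}\frac{r}{|y-a|}u(y)\,dy$. Then
\[
\big|4\pi P_u(X_{a,r})-m(a,r)\,(m(a,r)-8\pi)\big|\le C\,\cT(a,r).
\]
\end{enumerate}
\end{lemma}

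\begin{proof}
For (1), multiply the equation by $X$, integrate by parts, and symmetrize the double integral. For (2), note that on $B(a,r)$ the kernel equals $1$ and the divergence equals $2$, which gives the main term. Consider the remaining pairs, say with $|y-a|\ge\max(r,|x-a|)$. For these the kernel is at most $Cr/|y-a|$ in absolute value. This follows from the Lipschitz bound on $X_{a,r}$ if $|y-a|\le4r$. If $|y-a|>4r$, the kernel vanishes unless $x\in B(a,2r)$, and then it is at most $2r/|x-y|$. Finally, the divergence term outside $B(a,r)$ is bounded by $C\int_{r\le|y-a|\le2r}u\le C\cT(a,r)$.
\end{proof}

\begin{lemma}[$\eps$-regularity]\label{lem-eps}
There is $\delta_0\in(0,1)$ such that, for every state and every Lipschitz function $\zeta$ on $\Sigma$ with $\int_{\supp\zeta}\rho\le\delta_0$,
\[
\int\zeta^2\Big(\rho^2+\frac{|\na\rho|^2}\rho\Big)\le C\int\zeta^2\big(\rho|\na\mu|^2+f^2+\rho\big)+C\int\rho|\na\zeta|^2 .
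\]
\end{lemma}

\begin{proof}
We expand $\rho|\na\mu|^2=|\na\rho|^2/\rho-2\na\rho\cdot\na\Phi+\rho|\na\Phi|^2$. By \eqref{basic},
\[
-2\int\zeta^2\na\rho\cdot\na\Phi=2\int\zeta^2\rho(f-\rho)+4\int\zeta\rho\,\na\zeta\cdot\na\Phi .
\]
Young's inequality now gives
\[
\int\zeta^2\frac{|\na\rho|^2}\rho\le\int\zeta^2\big(\rho|\na\mu|^2+f^2+3\rho^2\big)+4\int\rho|\na\zeta|^2 .
\]
On the other hand, the embedding $W^{1,1}\subset L^2$ applied to $\zeta\rho$ and the Cauchy--Schwarz inequality give
\[
\int\zeta^2\rho^2\le C\delta_0\int\Big(\zeta^2\frac{|\na\rho|^2}\rho+\rho|\na\zeta|^2+\rho\zeta^2\Big).
\]
For small $\delta_0$ the two estimates prove the lemma.
\end{proof}

\subsection{Profiles}
We now prove an analogue, for arbitrary states, of the theorems of Brezis--Merle \cite{BM} and Li--Shafrir \cite{LS}. It is important that no bound on the entropy is assumed.

\begin{definition}[scales and profiles]
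Let $(\rho_n,c_n)$ be a sequence of states and fix a chart. A \emph{scale} is a sequence $(a_n,r_n)$ such that $a_n$ converges to a point of $B_3$, $r_n>0$ and $r_nh_n\to0$. A \emph{profile} at this scale is a vague limit on $\R^2$, along a subsequence, of the measures with densities
\[
U_n(y)=r_n^2\,u_n(a_n+r_ny).
\]
\end{definition}

We pass to subsequences without comment. A diagonal argument gives two ways of changing scale. If a profile $\nu$ has an atom of mass $m$ at $z$ and $\lambda_n\to0$ slowly enough, then the scale $(a_n+r_nz,\lambda_nr_n)$ has the profile $m\boldsymbol\delta$, where $\boldsymbol\delta$ is the Dirac mass at the origin. If $R_n\to\infty$ slowly enough, then $(a_n,R_nr_n)$ is a scale with profile $\nu(\R^2)\boldsymbol\delta$.

\begin{theorem}[quantization]\label{thm-quant}
The total mass of every nonzero profile belongs to $8\pi\N$.
\end{theorem}

\begin{proof}
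By \eqref{localeq} and \eqref{bbounds}, on each compact set $Q\subset\R^2$ and for large $n$,
\begin{equation}\label{rescaled}
\begin{gathered}
\na U_n=U_n\na\Gamma*U_n+U_n(b_n'+b_n''),\\
\int_QU_n|b_n'|^2\le Cr_n^2h_n\to0,\qquad\|b_n''\|_{L^4(Q)}^2\le Cr_nh_n\to0 .
\end{gathered}
\end{equation}
If $\zeta$ is supported in $Q$ and $\int_{\supp\zeta}U_n\le\delta_0$, then Lemma~\ref{lem-eps} rescales to
\begin{equation}\label{epsrescaled}
\int\zeta^2\big(U_n^2+|\na\sqrt{U_n}|^2\big)\le C\big(r_n^2h_n\|\zeta\|_\infty^2+\|\na\zeta\|_\infty^2\big).
\end{equation}

\medskip
\noindent\textbf{(i) The regular part.}
Let $\nu$ be a profile and let $Z$ be the finite set of its atoms of mass at least $\delta_0$. By \eqref{epsrescaled}, $\sqrt{U_n}$ is bounded in $H^1_{\rm loc}(\R^2\setminus Z)$. Hence $U_n\to U$ in $L^p_{\rm loc}(\R^2\setminus Z)$ for all $p<\infty$, and $\nu$ is the sum of $U\,dy$ and of atoms of masses $m_z$ at the points $z\in Z$.

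We have $\na\Gamma*U_n\to\na\Gamma*\nu$ locally uniformly outside $Z$. Indeed, nearby mass is handled by the convergence in $L^4_{\rm loc}$, and mass at intermediate distance by vague convergence, while mass at distance more than $R$ contributes at most $M/R$. Passing to the limit in \eqref{rescaled}, we get $\na U=U\na v$ outside $Z$, where
\[
v(y)=\frac1{2\pi}\int\log\frac{1+|x|}{|y-x|}\,d\nu(x).
\]
As $\R^2\setminus Z$ is connected, $U=Ae^v$ for a constant $A\ge0$. Near $z\in Z$, the function $e^v$ is bounded below by a positive multiple of $|y-z|^{-m_z/2\pi}$. Since $U$ is integrable, $U=0$ as soon as one atom has mass at least $4\pi$.

If $Z=\emptyset$, then $U$ is $C^1$, and Lemma~\ref{lem-virial} applies to it with $b=0$. Letting $r\to\infty$ shows that $\nu(\R^2)\in\{0,8\pi\}$.

\medskip
\noindent\textbf{(ii) Every atom has mass at least $8\pi$.}
Let $z\in Z$ and $0<\beta<m_z$. Take a closed disc centered at $z$ that contains no other atom. Let $\eps_n$ be the least radius for which the maximum of $\int_{B(y,\eps_n)}U_n$, over $y$ in this disc, equals $\beta$, and let $y_n$ be a maximizer. Then $\eps_n\to0$. Every limit point of $y_n$ is an atom, so $y_n\to z$. A profile $\nu'$ at the scale $(a_n+r_ny_n,\eps_nr_n)$ therefore satisfies
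\begin{equation}\label{subprofile}
\beta\le\nu'(\R^2)\le m_z,\qquad\nu'(\{y\})\le\beta\quad\text{for all }y\in\R^2 .
\end{equation}
For $\beta=\delta_0/2$, part (i) gives $\nu'(\R^2)=8\pi$, and so $m_z\ge8\pi$.

Combining this with (i), we see that a nonzero profile either has no atoms and mass $8\pi$, or is a finite sum of atoms of mass at least $8\pi$.

\medskip
\noindent\textbf{(iii) No mass is lost between scales.}
Let $m$ be the mass of an atom of some profile. After a change of scale, we may assume that $U_n\to m\boldsymbol\delta$. Apply the construction of (ii) with $\beta=m-\delta_0/2$, and translate so that $y_n=0$; this does not change the limit of $U_n$. Let $m'=\nu'(\R^2)$, so that $m'\ge8\pi$ and $m-\delta_0/2\le m'\le m$. We claim that $m'=m$.

Choose $s_n=R_n\eps_n\to0$, with $R_n\to\infty$ so slowly that $s_n^2U_n(s_n\,\cdot)\to m'\boldsymbol\delta$. For $U_n$, the masses $m(0,1)$ and $m(0,s_n)$ tend to $m$ and $m'$, while $\cT(0,1)$ and $\cT(0,s_n)$ tend to zero. Let $X_n=X_{0,1}-X_{0,s_n}$. By Lemma~\ref{lem-virial},
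\begin{equation}\label{neck}
m(m-8\pi)-m'(m'-8\pi)=4\pi\lim_{n\to\infty}\int U_n\,(b_n'+b_n'')\cdot X_n .
\end{equation}
The fields $X_n$ are uniformly bounded and uniformly Lipschitz. They are supported in $\{s_n\le|y|\le2\}$, where the mass of $U_n$ tends to $m-m'\le\delta_0/2$. Hence \eqref{epsrescaled} applies with $\zeta=|X_n|$ and gives $\|U_nX_n\|_2\le C$. By \eqref{rescaled} and the Cauchy--Schwarz inequality, the limit in \eqref{neck} is zero. Thus $(m-m')(m+m'-8\pi)=0$, which proves the claim.

\medskip
\noindent\textbf{(iv) Induction.}
We show by induction on $k$ that every atom of mass $m<8\pi k$, of any profile, has $m\in8\pi\N$. For $k=1$ there are no such atoms. Let $m<8\pi(k+1)$ and take $\nu'$ from (iii), which has total mass $m$. If $\nu'$ has no atoms, then $m=8\pi$. Otherwise $\nu'$ is a sum of atoms, and by \eqref{subprofile} there are at least two of them. Each then has mass at most $m-8\pi<8\pi k$, and the induction hypothesis gives $m\in8\pi\N$. Together with the conclusion of (ii), this proves the theorem.
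\end{proof}

\begin{corollary}\label{cor-residual}
If $M\notin8\pi\N$, there is $\kappa\in(0,1)$ such that every state has the following properties.
\begin{enumerate}[label=(\arabic*),leftmargin=2em]
\item The set $\{\rho\ge\kappa\}$ has area at least $\kappa h^{-2}$.
\item If $\cD\le\kappa$, then $\|\rho\|_2\le1/\kappa$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Otherwise there are states for which $S_n=\{\rho_n\ge1/n\}$ has area $|S_n|\le h_n^{-2}/n$. Put $r_n=n^{-1/4}/h_n$, so that $r_nh_n\to0$ and $|S_n|/r_n^2\to0$.

A maximal disjoint family of balls of radius $2r_n$ and mass greater than $\delta_0$ has at most $M/\delta_0$ members. Pass to a subsequence and group those centers whose distances are $O(r_n)$. We obtain $R<\infty$ and points $a_n^1,\dots,a_n^k$, with $d(a_n^i,a_n^j)/r_n\to\infty$ for $i\ne j$, such that $B(x,2r_n)$ has mass at most $\delta_0$ for every $x$ in
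\[
E_n=\Sigma\setminus\bigcup_jB(a_n^j,Rr_n).
\]
Cover $E_n$ by balls of radius $r_n$ centered in $E_n$ whose doubles have bounded overlap. Summing Lemma~\ref{lem-eps} over these balls gives $\int_{E_n}\rho_n^2\le C(h_n+r_n^{-2})\le Cr_n^{-2}$. Hence
\[
\int_{E_n}\rho_n\le\frac{|\Sigma|}n+\frac{C|S_n|^{1/2}}{r_n}\to0 .
\]
It follows that $M$ is the sum of the total masses of profiles at the scales $(a_n^j,r_n)$. By Theorem~\ref{thm-quant}, $M\in8\pi\N$, a contradiction.

(2) Otherwise there are states with $\cD_n\to0$ and $\|\rho_n\|_2\to\infty$. Let $\nu$ be a weak limit of $\rho_n$ on $\Sigma$, and let $Z$ be the set of its atoms of mass at least $\delta_0$. By Lemma~\ref{lem-eps}, $Z\neq\emptyset$, and $\rho_n\to\rho$ in $L^p_{\rm loc}(\Sigma\setminus Z)$ for all $p<\infty$. Since $h_n$ is bounded, the mass of each $z\in Z$ is the mass of a profile at a scale $(z,r_n)$ with $r_n\to0$ slowly. So it belongs to $8\pi\N$.

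By \eqref{basic}, $\psi_n$ is bounded in $H^2(\Sigma)$ and $\Phi_n$ is bounded in $H^2_{\rm loc}(\Sigma\setminus Z)$. Thus $\Phi_n\to\Phi=G\nu+\psi$ in $H^1_{\rm loc}(\Sigma\setminus Z)$, with $\psi$ bounded. Also $\|\na\rho_n-\rho_n\na\Phi_n\|_1^2\le M\cD_n\to0$. Therefore $\rho=Ae^\Phi$ on $\Sigma\setminus Z$ for a constant $A$. By \eqref{green}, $e^\Phi$ is at least a positive multiple of $d(\cdot,z)^{-4}$ near $z\in Z$, so $A=0$. Again $M\in8\pi\N$, a contradiction.
\end{proof}

\section{Lower bound of density}\label{sec-lower}

In this section $(\rho,c)$ is a solution of \eqref{KS}, so that $\p_t\rho=\na\cdot(\na\rho-\rho\na\Phi)$. We set $\ell=\log_+(1/\rho)$ and let $L$ be any number with
\begin{equation}\label{defL}
\|c_0\|_2+\int\ell(0)\le L .
\end{equation}
Constants that also depend on $L$ are denoted by $C_L$. We first note that
\begin{equation}\label{cL2}
\|c(t)\|_2\le C_L\qquad\text{for all }t<\Tm .
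\end{equation}
For $\tau=0$ this follows from $\|c\|_2\le\|G\rho\|_2$. For $\tau>0$ it follows from Duhamel's formula and the estimate $\|e^{t\Delta}g\|_2\le C(1+t^{-1/2})e^{-t/C}\|g\|_1$ for $g$ of mean zero.

\begin{lemma}[integral estimate]\label{lem-integral}
For every finite $T\le\Tm$ with $\int_0^T\cD\,dt<\infty$, the integral $\int\ell(t)$ is bounded on $[0,T)$. Moreover, let $0\le t_0<t_1<\Tm$ with $t_1-t_0\le1$, and assume that either $t_1\le1$ or $M\notin8\pi\N$. Then
\begin{equation}\label{eq-integral}
\int_{t_0}^{t_1}\|\ell(t)\|_{H^1}\,dt\le C_L\Big(1+\int_0^{t_1}\cD\,dt\Big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Psi(s)=s-1-\log s$ for $0<s<1$ and $\Psi(s)=0$ for $s\ge1$. Put $Y=\int\Psi(\rho)\ge0$, so that $Y\le\int\ell\le Y+|\Sigma|$. Since $\Psi''(s)=s^{-2}$ for $s<1$, we obtain from \eqref{basic}
\begin{align*}
Y'&=-\int|\na\ell|^2-\int\na\ell\cdot\na\Phi=-\int|\na\ell|^2+\int\ell\,(\bar\rho+\Delta\psi-\rho)\\
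&\le-\int|\na\ell|^2+\bar\rho\int\ell-\int\na\ell\cdot\na\psi .
\end{align*}
By \eqref{cL2} we have $\|\psi\|_2\le C_L$, and so $\|\na\psi\|_2^2\le\|\psi\|_2\|\Delta\psi\|_2\le C_L\sqrt h$. Hence
\begin{equation}\label{Yineq}
Y'+\frac12\|\na\ell\|_2^2\le\bar\rho\int\ell+C_L\sqrt h .
\end{equation}
Note also that $\|\ell\|_{H^1}\le C(1+Y+\|\na\ell\|_2^2)$. Gr\"onwall's lemma and the Cauchy--Schwarz inequality now give the first assertion, and also \eqref{eq-integral} when $t_1\le1$.

Suppose that $M\notin8\pi\N$, and let $S=\{\rho\ge\kappa\}$. We have $\ell\le\log(1/\kappa)$ on $S$. By Corollary~\ref{cor-residual}(1) and the Poincar\'e--Sobolev inequality,
\[
\bar\ell\le\log\frac1\kappa+|S|^{-1/8}\|\ell-\bar\ell\|_8\le C+Ch^{1/4}\|\na\ell\|_2 .
\]
Thus $(1+\bar\rho)\int\ell\le\frac14\|\na\ell\|_2^2+C\sqrt h$, and \eqref{Yineq} improves to
\[
Y'+Y+\frac14\|\na\ell\|_2^2\le C_L\sqrt h .
\]
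For $t\le t_1$ this yields
\[
Y(t)+\frac14\int_0^te^{s-t}\|\na\ell(s)\|_2^2\,ds\le L+C_L\Big(\int_0^te^{s-t}h(s)\,ds\Big)^{1/2},
\]
and \eqref{eq-integral} follows.
\end{proof}

Next we pass to a pointwise bound, by duality with the adjoint equation and Nash's method \cite{Nash}. The drift $\na\Phi$ is not bounded uniformly, but we only need the one-sided bound $\Delta\Phi\le f$.

\begin{lemma}[pointwise estimate]\label{lem-pointwise}
Let $\Lambda\ge2$ and $1/\Lambda<t_*<\Tm$. Suppose that
\begin{equation}\label{goodtime}
\int_{t_*-s}^{t_*}h\,dt\le\Lambda s\qquad\text{for all }0<s\le1/\Lambda .
\end{equation}
Then
\[
\log\frac1{\min\rho(t_*)}\le C+C\sqrt{\log\Lambda}\;\Lambda\int_{t_*-1/\Lambda}^{t_*}\|\ell(t)\|_{H^1}\,dt .
\]
\end{lemma}

\begin{proof}
The function $z=-\log\rho$ satisfies
\[
\p_tz=\Delta z-\na\Phi\cdot\na z-|\na z|^2+\Delta\Phi .
\]
Let $p_0$ be a smooth probability density. For $0\le s\le1/\Lambda$, let $p(s)$ solve
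\[
\p_sp=\Delta p+\na\cdot\big(p\,\na\Phi(t_*-s)\big),\qquad p(0)=p_0 .
\]
This is a linear parabolic equation with Lipschitz coefficients, and each $p(s)$ is a probability density. Below, $z,\Phi,f,h$ are evaluated at time $t_*-s$. Integration by parts gives
\begin{equation}\label{duality}
-\frac d{ds}\int zp=\int p\,(\Delta\Phi-|\na z|^2)\le\int pf\le C\sqrt h\,\|p\|_2 .
\end{equation}

Let $y=\|p\|_2^2$. Using $\Delta\Phi\le f$ again, together with $\|p\|_4^2\le C\|p\|_2\|p\|_{H^1}$, we find
\[
y'=-2\|\na p\|_2^2+\int p^2\Delta\Phi\le-2\|\na p\|_2^2+\|f\|_2\|p\|_4^2\le-\|p\|_{H^1}^2+Chy .
\]
Nash's inequality gives $y^2\le C\|p\|_{H^1}^2$, and the integral of $h$ over our time interval is at most $1$. It follows that $y(s)\le C/s$, independently of $p_0$.

Put $s_j=2^{-j}/\Lambda$. By the Cauchy--Schwarz inequality on each interval $[s_{j+1},s_j]$ and \eqref{goodtime},
\[
\int_0^{1/\Lambda}\sqrt{h/s}\,ds\le\sum_{j\ge0}(\Lambda s_j\log2)^{1/2}\le C .
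\]
Integrating \eqref{duality} and using $z\le\ell$, we get
\[
\int z(t_*)\,p_0\le C+\int\ell(t_*-s)\,p(s).
\]
For $\frac1{2\Lambda}\le s\le\frac1\Lambda$, Jensen's inequality gives $\int p\log(e+p)\le\log(e+y)\le C\log\Lambda$. By \eqref{trudinger}, the last integral above is then at most $C\sqrt{\log\Lambda}\,\|\ell(t_*-s)\|_{H^1}$. We average over these $s$ and take the supremum over $p_0$.
\end{proof}

\section{{\L}ojasiewicz inequality at infinity}\label{sec-LS}

In this section $(\rho,c)$ is a state of arbitrary mass $M$. Dropping the term $\alpha c^2/2$ and minimizing over $c$, we have
\begin{equation}\label{Flower}
\cF(\rho,c)\ge\int\rho\log\rho-\frac12\int\rho\,G\rho-C .
\end{equation}

\begin{lemma}[energy and entropy]\label{lem-FH}
Every state satisfies $-\cF\le C+C\log(hH)$.
\end{lemma}

\begin{proof}
Fix a point of $\Sigma$, represented by $a\in B_1$ in one of the charts, and write $m(r)=m(a,r)$. For $0<r\le1$, Lemma~\ref{lem-virial} and \eqref{bbounds} give
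\[
8\pi\,(m(r)-8\pi)_+\le|m(r)(m(r)-8\pi)|\le C\,\cT(a,r)+Cr\sqrt{hH}.
\]
The first error term is summable over all scales, because Fubini's theorem gives
\[
\int_0^\infty\cT(a,r)\,\frac{dr}r=\int u\le M .
\]
We use the displayed bound for $r\le(hH)^{-1/2}$, and the bound $m(r)\le M$ for larger $r$. This gives
\[
\int_0^1(m(r)-8\pi)_+\frac{dr}r\le C+C\log(hH).
\]
Let $\rho^*$ be the Hardy--Littlewood maximal function of $\rho$. Since $m(r)\le Cr^2\rho^*(a)$,
\[
\int_0^1\min(m(r),8\pi)\,\frac{dr}r\le C+4\pi\log(1+\rho^*(a)).
\]
By \eqref{green} and the last two estimates,
\[
\frac12G\rho(a)\le C+\frac1{4\pi}\int_0^1m(r)\frac{dr}r\le C+C\log(hH)+\log(1+\rho^*(a)).
\]
The coefficient of the last logarithm is exactly one, so this term combines with the entropy in \eqref{Flower}. By Jensen's inequality,
\begin{align*}
-\cF&\le C+C\log(hH)+\int\rho\log\frac{1+\rho^*}\rho\\
&\le C+C\log(hH)+M\log\Big(\frac1M\int(1+\rho^*)\Big).
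\end{align*}
The $L\log L$ maximal inequality $\int\rho^*\le CH$ completes the proof.
\end{proof}

\begin{lemma}[entropy and minimum of density]\label{lem-HJ}
Every state with $\cF\le0$ satisfies $H\le Ch/\min\rho$.
\end{lemma}

\begin{proof}
Let $J=\min\rho$, and note that $J\le\bar\rho$. Multiplying the definition of $q$ by $c$ gives $\int(|\na c|^2+\alpha c^2)=\int\rho c-\int qc$. Therefore
\[
\int\rho\log\rho=2\cF-\int\rho\mu-\int\rho V+\int qc .
\]
Since $\cF\le0$ and $H\le\int\rho\log\rho+C$, we obtain from \eqref{basic}
\[
H\le Ch-M\bar\mu+\int\rho\,|\mu-\bar\mu| .
\]
As $c$ has mean zero, $-\bar\mu\le\log(1/J)+C\le C/J$. Moreover $\|\na\mu\|_2^2\le h/J$, so \eqref{trudinger} and the Poincar\'e inequality bound the last integral by $C\sqrt{Hh/J}$. Thus $H\le Ch/J+C\sqrt{Hh/J}$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-LS}]
By Lemma~\ref{lem-HJ} and $\min\rho\le\bar\rho$, we have $hH\le C(h/\min\rho)^2$. Lemma~\ref{lem-FH} then gives
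\begin{equation}\label{LSlog}
|\cF|\le C+C\log\frac h{\min\rho},
\end{equation}
which is \eqref{eq-LS}.
\end{proof}

\section{Proofs of main theorems}\label{sec-proofs}

\subsection{Proof of Theorem~\ref{thm-criterion}}
We write $\cF(t)=\cF(\rho(t),c(t))$. The following lemma shows that a very negative energy doubles within a short time. It is used for both Theorem~\ref{thm-criterion} and Theorem~\ref{thm-main}.

\begin{lemma}[doubling of energy]\label{lem-doubling}
Assume \eqref{defL} and $\cF(0)\le L$. Let $T^*=\Tm$ if $M\notin8\pi\N$, and $T^*=\min(\Tm,1)$ otherwise. There is $B_0=B_0(\Omega,M,\tau,\alpha,V,L)\ge2$ such that for every $B\ge B_0$ the interval
\[
\{t\in[0,T^*):\ -2B\le\cF(t)\le-B\}
\]
has length at most $B^{-1/4}$. Consequently, if $t_0<T^*$ and $\cF(t_0)\le-B_0$, then
\begin{equation}\label{lifespan}
T^*\le t_0+7\,|\cF(t_0)|^{-1/4}.
\end{equation}
\end{lemma}

\begin{proof}
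Let $B\ge2$ and suppose that the length exceeds $T:=B^{-1/4}$. Then the interval contains a closed interval $I\subset(0,T^*)$ of length $T$. By \eqref{dissipation},
\[
\int_0^{\max I}\cD\,dt\le(1+\tau)(L+2B).
\]
Together with Lemma~\ref{lem-integral}, this gives
\[
\int_Ih\,dt\le C_LB,\qquad\int_I\|\ell\|_{H^1}\,dt\le C_LB^{1/2}.
\]
Apply the weak-type $(1,1)$ maximal inequality on $\R$ to the two integrands, extended by zero outside $I$. We find a time $t_*$ in the second half of $I$ such that, for all $0<s\le T/2$,
\[
\frac1s\int_{t_*-s}^{t_*}h\,dt\le\Lambda:=C_LB^{5/4},\qquad\frac1s\int_{t_*-s}^{t_*}\|\ell\|_{H^1}\,dt\le C_LB^{3/4}.
\]
We may take $C_L\ge2$, so that $\Lambda\ge2$ and $1/\Lambda\le T/2$. By continuity $h(t_*)\le\Lambda$, and by Lemma~\ref{lem-pointwise},
\[
\log\frac1{\min\rho(t_*)}\le C_LB^{3/4}\sqrt{\log B}.
\]
Inequality \eqref{LSlog} at time $t_*$ now gives
\[
B\le C_L\log B+C_LB^{3/4}\sqrt{\log B}.
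\]
This is false for large $B$, which proves the first assertion. To obtain \eqref{lifespan}, apply it with $B=2^j|\cF(t_0)|$ for $j\ge0$. These intervals cover $[t_0,T^*)$, and $\sum_{j\ge0}2^{-j/4}<7$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-criterion}]
Take $K>\max(B_0,7^4)$. By \eqref{lifespan},
\[
\min(\Tm,1)\le T^*\le7\,|\cF(0)|^{-1/4}<1 .
\]
If $\p\Omega\neq\emptyset$, we apply this on $\Sigma$ with $2L$ in place of $L$. The energy on $\Sigma$ is twice the energy on $\Omega$, so the stated bound follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-main}}
We first record the convergence of bounded solutions in the generality of \textbf{(A1)}--\textbf{(A3)}. This step is not new; it follows the method of \cite{Si,FLP,CJS}.

\begin{lemma}[bounded solutions]\label{lem-bounded}
Let $M>0$ be arbitrary. If $\sup_t\|\rho(t)\|_2<\infty$, then the solution converges in $C^\infty(\Omega)$ to a stationary state.
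\end{lemma}

\begin{proof}
In this proof we work on $\Omega$. By \eqref{continuation}, the solution is global and its orbit for $t\ge1$ is precompact in $C^\infty$. Define
\[
\rho_c=\frac{Me^{c-V}}{\int e^{c-V}},\qquad\cE(c)=\frac12\int(|\na c|^2+\alpha c^2)-M\log\Big(\frac1M\int e^{c-V}\Big).
\]
Then
\[
\cF(\rho,c)=\cE(c)+\int\rho\log\frac\rho{\rho_c},\qquad\cE'(c)=\rho-\rho_c-q .
\]
Along the orbit, $\rho$ and $c$ are uniformly bounded. The logarithmic Sobolev inequality on $\Omega$ and its stability under bounded changes of weight give
\begin{equation}\label{LSI}
\|\rho-\rho_c\|_2^2\le C'\int\rho\log\frac\rho{\rho_c}\le C'\cD ,
\end{equation}
where the constants $C'$ may depend on the solution. Since $\cF$ is bounded below on the orbit, there are $t_k\to\infty$ with $\cD(t_k)\to0$ along which the solution converges to some $(\rho_*,c_*)$. By \eqref{LSI}, $\rho_*=\rho_{c_*}$ and $\cE'(c_*)=0$. So $(\rho_*,c_*)$ is a stationary state, and $\cF(t)$ decreases to $\cE(c_*)$.

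By Trudinger's inequality, $\cE$ is real analytic on the space of mean-zero $H^1$ functions. Its Hessian is a compact perturbation of an isomorphism onto the dual space, and hence is Fredholm of index zero. For such a functional, the {\L}ojasiewicz--Simon inequality \cite{Si,Ch} provides $\theta\in[1/2,1)$ with
\[
|\cE(c)-\cE(c_*)|^\theta\le C'\|\cE'(c)\|_{(H^1)^*}
\]
for all $c$ near $c_*$ in $H^1$. Since $\cD$ is bounded on the orbit, \eqref{LSI} then gives $(\cF(t)-\cE(c_*))^\theta\le C'\sqrt{\cD(t)}$ whenever $c(t)$ is near $c_*$.

The equations give $\|\p_t\rho\|_{(H^1)^*}+\|\p_tc\|_2\le C'\sqrt\cD$; if $\tau=0$, differentiate the elliptic equation in time. We may assume $\cF(t)>\cE(c_*)$ for all $t$, as otherwise the solution becomes stationary. Near $(\rho_*,c_*)$ we thus have
\[
\|\p_t\rho\|_{(H^1)^*}+\|\p_tc\|_2\le-C'\frac d{dt}\big(\cF(t)-\cE(c_*)\big)^{1-\theta}.
\]
On the closure of the orbit, the topologies of $(H^1)^*\times L^2$ and $C^\infty$ coincide. Integrating from a large $t_k$ shows that the solution never leaves the neighborhood in which this inequality holds, and that it has finite length. It therefore converges to $(\rho_*,c_*)$.
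\end{proof}

We also need the usual $L^2$ estimate. Let $y=\|\rho\|_2^2$. By \eqref{basic} and $\|\rho\|_4^2\le C\|\rho\|_2\|\rho\|_{H^1}$,
\begin{equation}\label{L2}
y'=-2\|\na\rho\|_2^2+\int\rho^3-\int\rho^2f\le-\|\rho\|_{H^1}^2+\int\rho^3+Chy .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Suppose that $\Tm=\infty$, and choose $L$ as in Lemma~\ref{lem-doubling}. Since $M\notin8\pi\N$, we have $T^*=\infty$. By \eqref{lifespan}, $\cF(t)>-B_0$ for all $t$. Hence
\begin{equation}\label{finiteD}
\int_0^\infty\cD\,dt<\infty .
\end{equation}

Since $\int\rho^3\le Cy\|\rho\|_{H^1}$, inequality \eqref{L2} gives $y'\le Cy^2+Chy$. Let $\kappa$ be as in Corollary~\ref{cor-residual}. By comparison with the ordinary differential equation, there are $T_0\in(0,1/2]$ and $C_0<\infty$ such that
\[
y(s)\le\kappa^{-2},\quad s\le t\le s+T_0,\quad\int_s^th\le1\qquad\Longrightarrow\qquad y(t)\le C_0 .
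\]
By \eqref{finiteD}, for all large $t$ we have $\int_{t-T_0}^th\le1$, and $\cD(s)\le\kappa$ for some $s\in[t-T_0,t]$. Corollary~\ref{cor-residual}(2) gives $y(s)\le\kappa^{-2}$, and so $y(t)\le C_0$. Thus $\rho$ is bounded in $L^2$, and Lemma~\ref{lem-bounded} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-threshold}]
By Corollary~\ref{cor-residual}(2), the densities of stationary states are uniformly bounded in $L^2$. So $\cF_*(M)>-\infty$ by \eqref{Flower}. A global solution converges smoothly to a stationary state, and therefore satisfies $\cF(0)\ge\lim_{t\to\infty}\cF(t)\ge\cF_*(M)$.
\end{proof}

\section{Application}\label{sec-app}

We can now identify the exact mass threshold for finite-time blow-up on every surface and every smooth planar domain. In part (1) of the next theorem the case $M<M_c$ is classical \cite{NSY,GZ}; we include a short proof that also covers the endpoint. The new statement is part (2).

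\begin{theorem}[critical mass]\label{thm-critical}
Assume \textup{\textbf{(A1)}} and \textup{\textbf{(A2)}}.
\begin{enumerate}[label=(\arabic*),leftmargin=2em]
\item If $M\le M_c$, then every solution is global.
\item If $M>M_c$ and $T>0$, then the data in \textup{\textbf{(A3)}} with $\Tm<T$ contain a nonempty set that is relatively open in $C^0\times W^{1,\infty}$.
\end{enumerate}
\end{theorem}

\begin{proof}
We work on $\Sigma$.

(1) We use the logarithmic Hardy--Littlewood--Sobolev inequality: if $\eta\ge0$ has mass $m\le8\pi$, then
\[
\frac12\int\eta\,G\eta\le\frac m{8\pi}\int\eta\log_+\eta+C .
\]
For a smooth metric this is the dual form of the sharp Moser--Trudinger inequality \cite{Fo}. By \eqref{green}, a Lipschitz conformal factor changes both sides only by bounded amounts. Apply it to $\eta=(\rho-1)_+$. Since $\rho-\eta=e^{-\ell}\le1$, inequality \eqref{Flower} gives
\begin{equation}\label{coercive}
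\cF\ge\frac1{8\pi}\Big(8\pi-M+\int e^{-\ell}\Big)\int\rho\log_+\rho-C .
\end{equation}
In particular $\cF$ is bounded below, and $\cD$ is integrable in time.

Suppose that $\Tm<\infty$. By Lemma~\ref{lem-integral}, $\int\ell$ stays bounded. By Jensen's inequality, $\int e^{-\ell}$ stays bounded away from zero. Hence $H$ is bounded by \eqref{coercive}. For $k>1$, the Gagliardo--Nirenberg inequality gives
\[
\int(\rho-k)_+^3\le C\|(\rho-k)_+\|_1\|\rho\|_{H^1}^2\le\frac{CH}{\log k}\|\rho\|_{H^1}^2 .
\]
For a large fixed $k$ we get $\int\rho^3\le\|\rho\|_{H^1}^2+Ck^3$. Now \eqref{L2} and Gr\"onwall's lemma bound $\|\rho\|_2$ on $[0,\Tm)$, contradicting \eqref{continuation}.

(2) Fix $m\in(8\pi,M)$ and a point $a\in\Sigma$, chosen on $\p\Omega$ if the boundary is nonempty. In a chart centered at $a$, which we take to be a reflected boundary chart in the latter case, let $\eta_\eps$ be the multiple of $\phi(|x|/\eps)$ with mass $m$. Set
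\[
\rho_0=\eta_\eps+\frac{M-m}{|\Sigma|},\qquad c_0=(\alpha-\Delta)^{-1}(\rho_0-\bar\rho_0).
\]
If there is a boundary, these data are even and so come from data on $\Omega$. The quantity $\|c_0\|_2+\int\log_+(1/\rho_0)$ is bounded independently of $\eps$. So is $c_0-G\rho_0=-\alpha Gc_0$ in $L^\infty$. By \eqref{green},
\[
\cF(\rho_0,c_0)=\int\rho_0\log\rho_0-\frac12\int\rho_0\,G\rho_0+O(1)=\Big(2m-\frac{m^2}{4\pi}\Big)\log\frac1\eps+O(1),
\]
which tends to $-\infty$ as $\eps\to0$. For a suitable $L$ and small $\eps$, the hypotheses of Theorem~\ref{thm-criterion} and the condition $7|\cF(\rho_0,c_0)|^{-1/4}<T$ hold with strict inequalities. These are open conditions.
\end{proof}

Finally, we show that Theorem~\ref{thm-main} needs a condition on the mass.

\begin{theorem}[blow-up in infinite time]\label{thm-sphere}
Let $\Omega$ be the unit sphere in $\R^3$, and let $\tau\ge0$, $\alpha=0$, $V=-\log(2+x_3)$ and $M=8\pi$. Then every solution is global and unbounded.
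\end{theorem}

\begin{proof}
Every solution is global by Theorem~\ref{thm-critical}(1). By Lemma~\ref{lem-bounded}, a bounded solution would converge to a stationary state. Such a state satisfies $-\Delta c+2=A(2+x_3)e^c$ for some $A>0$. Then $v=\frac12(c+\log(A/2))$ solves
\[
-\Delta v+1=(2+x_3)e^{2v}.
\]
The Kazdan--Warner identity \cite{KW} states that $\int\na K\cdot\na x_3\,e^{2v}=0$ whenever $-\Delta v+1=Ke^{2v}$ on the sphere. This is impossible for $K=2+x_3$.
\end{proof}

\end{document}
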